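# The threshold for sparse convex optimization is exactly the condition number

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many nonzeros does an efficient algorithm need in order to match the best $k$-sparse solution of a convex problem with condition number $\kappa$? We show that the answer is $\kappa k$, with leading constant one. For every fixed $\kappa>1$ and $c<1$, matching the optimum with $c\kappa k$ nonzeros is NP-hard, already for least squares. For every $c>1$, a deterministic first-order method does it to relative error $\varepsilon$ in $O(\kappa\log(\kappa/\varepsilon))$ iterations. More generally, with $s$ nonzeros the optimal approximation ratio for the decrease in the objective is $\min\{1,s/(\kappa k)\}$. The same results hold with rank in place of sparsity. In particular, the hardness conjecture of Axiotis and Sviridenko follows from $\mathrm P\ne\mathrm{NP}$. It was previously known only under the Small-Set Expansion Hypothesis.

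## 1. Introduction

Let $\Sigma_s$ be the set of vectors in $\mathbb R^n$ with at most $s$ nonzeros. In the *rank version*, $\Sigma_s$ is the set of matrices of rank at most $s$. The norm $\|\cdot\|$ is Euclidean or Frobenius. For an objective $f$, define

$$G(x)=f(0)-f(x),\qquad \mathrm{OPT}_s=\sup_{x\in\Sigma_s}G(x).$$

The goal of sparse convex optimization is to find $x\in\Sigma_s$ with $G(x)\ge \mathrm{OPT}_k$, up to a small error, with $s$ as small as possible.

The governing parameter is the condition number $\kappa$, the ratio of the smoothness and strong convexity constants of $f$. The restricted condition number $\kappa_j\le\kappa$ is the same ratio along $j$-sparse directions.

### Previous results

**Algorithms.** The following bounds all hold with suitable restricted condition numbers.

- Iterative hard thresholding needs $s=O(\kappa^2k)$ [JTK14].
- Axiotis and Sviridenko obtained $s=O(\kappa k)$ by adaptive regularization [AS21, AS22]. For rank they obtained $O(k(\kappa+\log(1/\varepsilon)))$ [AS22].
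- The best constant I know of is due to Liu and Barber [LB20], who also treat rank. Their method works when $s>(2\kappa-1)k$. They prove that $2\kappa-1$ is optimal among all iterations $x\leftarrow\Psi(x-\nabla f(x)/\beta)$, where $\Psi$ is any map into $\Sigma_s$ and $\beta$ is the smoothness constant.
- For smaller $s$, greedy selection achieves a $1-e^{-s/(\kappa k)}$ fraction of $\mathrm{OPT}_k$. At $s=k$, selecting the largest marginal correlations achieves $1/\kappa$ [DK11, EKDN18].

**Hardness.** The classical hardness results [Nat95, FKT15] are not calibrated to $\kappa$. Axiotis and Sviridenko conjectured that no polynomial-time algorithm achieves $s=O(k\kappa_{s+k}^{1-\eta})$ for any $\eta>0$ [AS21, Conjecture 27].

Lin, Mirrokni and Woodruff [LMW26] recently proved this for least squares, assuming a randomized form of the Small-Set Expansion Hypothesis. Optimizing the parameters in their gap theorem gives hardness for $s/k<(\kappa+3)/4$ under that hypothesis.

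### New results

**Theorem 1 (gap reduction).** Fix a rational $\varepsilon\in(0,1)$. There is a deterministic reduction that takes a 3CNF formula $\psi$ of size $\nu\ge2$ and a rational $\kappa>1$, and outputs an integer $k\geq1$ and a rational least-squares objective

$$f(x)=\|Ax-b\|^2,\qquad I\preceq A^\top A\preceq\kappa I,$$

with the following properties.

- If $\psi$ is satisfiable, then $\mathrm{OPT}_k\ge(1-\varepsilon)k$.
- If $\psi$ is unsatisfiable, then $\mathrm{OPT}_s\le\big((1+\varepsilon)s+\varepsilon k\big)/\kappa$ for every $s$.

The number of variables is at most $\nu^{O_\varepsilon(\log 2\kappa)}$. The running time is polynomial in this bound and the bit length of $\kappa$. The same statement holds in the rank version, with $A$ a linear map on matrices.

**Corollary 2 (hardness).** Fix $0<c<\gamma\le1$. Consider the following task: given $A,b,k$ with $I\preceq A^\top A\preceq\kappa I$, find $x$ of sparsity (or rank) at most $c\kappa k$ with $G(x)\ge\gamma\,\mathrm{OPT}_k-1$.

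1. For every fixed rational $\kappa>1$, the task is NP-hard.
2. Let $\kappa=\kappa(n)$ be rational and computable in time $\mathrm{poly}(n)$, with $1<\kappa(n)\le2^{(\log n)^{1-\eta}}$ for a fixed $\eta\in(0,1)$. Then the task has no quasi-polynomial-time algorithm unless all of NP does.

For the matching algorithm, write $D_f(x,y)=f(x)-f(y)-\langle\nabla f(y),x-y\rangle$. We need only restricted assumptions: for all $y\in\Sigma_s$,

$$D_f(x,y)\ge\tfrac\alpha2\|x-y\|^2\quad(x\in\Sigma_k),\qquad D_f(x,y)\le\tfrac\beta2\|x-y\|^2\quad(x\in\Sigma_s).\tag{1}$$

**Theorem 3 (algorithm).** Let $f$ be a differentiable function of vectors or matrices satisfying (1), with $0<\alpha\le\beta$ and $\kappa=\beta/\alpha$. Given $s,\alpha,\beta$ and $\delta,\varepsilon\in(0,1)$, a deterministic algorithm finds $x\in\Sigma_s$ with

$$G(x)\ \ge\ (1-\varepsilon)\min\Big\{1,\ (1-\delta)^2\frac{s}{\kappa k}\Big\}\,\mathrm{OPT}_k\tag{2}$$

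in $\lceil8\kappa\delta^{-2}\ln(\kappa/\varepsilon)\rceil$ iterations. Each iteration evaluates $f$ and $\nabla f$ once, at points of $\Sigma_s$. It uses $O(n\log n)$ further operations for vectors, or $O(1)$ singular value decompositions for matrices.

If $s>\kappa k$, the choice $\delta=(1-\kappa k/s)/2$ makes the minimum in (2) equal to one. If $s=\lceil\kappa k\rceil$, the choice $\delta=\varepsilon$ gives ratio at least $1-3\varepsilon$.

Operations are counted in exact arithmetic. For rational sparse least squares with fixed rational $\kappa,\delta,\varepsilon$, the algorithm makes a constant number of rational iterations, so its bit complexity is also polynomial.

Condition (1) involves smoothness along $2s$-sparse directions. A slower variant works with exactly the parameter $\kappa_{s+k}$ of the conjecture.

**Theorem 4.** Let $f$ be a least-squares objective on $\mathbb R^n$ that is $\alpha$-strongly convex along $(s+k)$-sparse directions and $\beta$-smooth along $s$-sparse directions. Given $s,\alpha,\beta$, guarantee (2) can be achieved with $\kappa=\beta/\alpha$ in $\mathrm{poly}(n,\kappa,1/\delta,1/\varepsilon)$ iterations.

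These results have three consequences.

- **The whole tradeoff is determined.** Unless $\mathrm P=\mathrm{NP}$, for fixed $\kappa$ and $s/k$ the supremum of the ratios achievable in polynomial time is $\min\{1,s/(\kappa k)\}$.
- **The Axiotis–Sviridenko conjecture holds if $\mathrm P\neq\mathrm{NP}$.** Suppose an algorithm achieves $s\le Ck\kappa_{s+k}^{1-\eta}$ with $\eta\in(0,1]$. Fix $\kappa$ with $C\kappa^{-\eta}\le1/2$. Since $\kappa_{s+k}\le\kappa$, the algorithm solves the task of Corollary 2 with $c=1/2$ and $\gamma=1$. A randomized algorithm would likewise give $\mathrm{NP}\subseteq\mathrm{BPP}$.
- **The ratio $1/\kappa$ for best-subset regression is optimal.** This is the case $c=1/\kappa$ of Corollary 2.

### Ideas and credit

As in [LMW26], the hard objective combines an all-ones linear term, a ridge term and a positive semidefinite penalty. Their penalty is a graph Laplacian. Ours is the squared distance to a subspace.

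The obstacle to starting from an ordinary PCP is that a cheating solution can spend its whole budget on a few PCP questions, using many labels for each. An expansion hypothesis rules out such localized solutions. We instead make them unprofitable, by encoding each label at many biases simultaneously. A single label looks like a $0/1$ vector at every bias. A diffuse combination of labels has a different amplitude at each bias, and the all-ones linear term can exploit only a few of these amplitudes.

Encoding label consistency as a subspace follows [GRSW16, BRS17]. Each level of our encoding is a derandomized version of the biased long code of [DS05]. The algorithm combines Nesterov's estimate sequences [Nes04] with the $k$-support norm [AFS12], in the variational form of [MPS14]. That norm is a standard relaxation for sparse ridge regression; see [YL26] and its references.

## 2. A subspace from a formula

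The hardness proof uses two published theorems.

**Gap 3SAT-5** [Fei98]. There are a constant $c_0>0$ and a polynomial-time reduction from 3SAT to formulas in which every clause has three distinct variables and every variable occurs in exactly five clauses. Satisfiable formulas map to satisfiable formulas. Unsatisfiable formulas map to formulas in which every assignment falsifies at least a $c_0$ fraction of the clauses.

**Parallel repetition** [Raz98]. Suppose a two-prover one-round game has answer sets of size 7 and value at most $1-\eta$. Then its $t$-fold repetition has value at most $2^{-c_1t}$, where $c_1>0$ depends only on $\eta$.

For $u\in\mathbb R^{W\times\Lambda}$ and $a\in W$, write $u_a\in\mathbb R^\Lambda$ for the block of $u$ at $a$.

**Lemma 5.** There is an absolute constant $c_1>0$ with the following property. Given $\psi$ and $t\ge1$, one can construct in time $\nu^{O(t)}$ finite sets $W,\Lambda$ and a rational basis of a subspace $\mathcal H\subseteq\mathbb R^{W\times\Lambda}$ such that:

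- If $\psi$ is satisfiable, some $u\in\mathcal H$ has every block equal to a standard basis vector.
- Otherwise, every $u\in\mathcal H$ satisfies $\sum_{a\in W}\|u_a\|_\infty\le\sqrt{2^{-c_1t}|W|}\;\|u\|$.

*Proof.* Apply the first theorem, and let $W_0$ be the set of clauses. The *labels* of a clause are its seven satisfying assignments, indexed by $[7]$. For each variable, put an edge between every two clauses containing it. This gives a loopless 12-regular multigraph with $6|W_0|$ edges. Distinct clauses $a,a'$ are joined by $e(a,a')\le3$ edges.

A labeling *violates* an edge if its two labels disagree on that edge's variable. If $\psi$ is unsatisfiable, every labeling violates at least a $c_0/12$ fraction of the edges. Indeed, give each variable its value in the first clause containing it. Each of the at least $c_0|W_0|$ falsified clauses then meets a violated edge.

*The subspace.* For an edge $e$ at $a$, let $\pi_{e,a}:\mathbb R^7\to\mathbb R^2$ sum the coordinates according to the value that each label gives to the variable of $e$. Each sum has at most four terms, so $\|\pi_{e,a}\|_{\rm op}^2\le4$. Define a symmetric matrix $L$ by

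$$\langle y,Ly\rangle=\sum_{e=\{a,a'\}}\|\pi_{e,a}y_a-\pi_{e,a'}y_{a'}\|^2 .$$

Then $0\preceq L\preceq 96I$, since $2\cdot4\cdot12=96$. Set

$$M_0=I-L/96,\quad M=M_0^{\otimes t},\quad \mathcal H=(\ker L)^{\otimes t},\quad W=W_0^t,\quad\Lambda=[7]^t.$$

The matrix $M$ is positive semidefinite and fixes every vector of $\mathcal H$.

A satisfying assignment gives $y\in\ker L$ whose blocks are standard basis vectors. Then $u=y^{\otimes t}$ proves the first claim. From now on, suppose $\psi$ is unsatisfiable.

*The entries of $M_0$.* Define a symmetric stochastic matrix by $w(a,a)=7/8$ and $w(a,a')=e(a,a')/96$ for $a\ne a'$. Call a label $i$ of $a$ and a label $i'$ of $a'$ *consistent* if they agree on all common variables. We claim that

$$|M_0((a,i),(a',i'))|\le w(a,a')\cdot\begin{cases}1&\text{if consistent},\\ 3/4&\text{otherwise.}\end{cases}\tag{3}$$

For $a=a'$, the entry is $7/8$ if $i=i'$, and lies in $[-1/8,0]$ otherwise. For $a\ne a'$, it is $1/96$ times the number of common variables on which the labels agree. For inconsistent labels this is at most $\frac23w(a,a')$. This proves (3).

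*A game.* The verifier chooses $a$ uniformly, then $a'$ with probability $w(a,a')$, and two independent fair bits. One prover receives $a$ and the first bit. The other receives $a'$ and the second bit. Each returns a label. The verifier rejects exactly when both bits are 1 and the labels are inconsistent.

Condition on both bits being 1. The two strategies are then labelings, which differ on some fraction $\mu$ of the clauses. With probability $7/8$ we have $a=a'$, and otherwise $(a,a')$ comes from a uniform directed edge. So the conditional rejection probability is at least

$$\tfrac78\mu+\tfrac18(c_0/12-\mu)\ge c_0/96 .$$

The game therefore has value at most $1-c_0/384$, and its $t$-fold repetition has value at most $2^{-c_1t}$.

*Soundness.* Given $u\in\mathcal H$, choose $\xi$ with blocks $\xi_a=\pm e_{i(a)}$ such that $\langle\xi,u\rangle=\sum_a\|u_a\|_\infty$. In the repeated game, let both provers ignore their bits and answer according to $i(\cdot)$. Given the clause tuples, they win with probability $(3/4)^d$, where $d$ is the number of inconsistent coordinates. Taking the product of (3) over the $t$ coordinates gives

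$$\langle\xi,M\xi\rangle\le|W|\Pr[\text{win}]\le2^{-c_1t}|W|.$$

Finally, Cauchy–Schwarz for the form defined by $M$ gives $\langle\xi,u\rangle=\langle\xi,Mu\rangle\le\langle\xi,M\xi\rangle^{1/2}\|u\|$. ∎

## 3. A multiscale encoding

Fix $\varepsilon\in(0,1)$ and $\kappa>1$, and define

$$\varphi(z)=\max\{2|z|-\varepsilon,\ -z^2\}.$$

In Section 4, the two branches will bound the contributions of coordinates inside and outside the support of a solution.

**Lemma 6.** There is a number $Q=Q(\varepsilon,\kappa)\le(2\kappa)^{O_\varepsilon(1)}$ with the following property. For every finite set $\Lambda$, one can construct a set $\Omega$, an integer $K\geq1$, subsets $C_i\subseteq\Omega$ of size $K$ for $i\in\Lambda$, and a rational linear map $T:\mathbb R^\Lambda\to\mathbb R^\Omega$ such that

$$\|\mathbf 1_{C_i}-Te_i\|^2\le\varepsilon K/\kappa\qquad(i\in\Lambda),\tag{4}$$

$$\sum_{\omega\in\Omega}\varphi((Tu)_\omega)-\frac{\|Tu\|^2}{\kappa}\le K\Big(Q\|u\|_\infty-\frac{\|u\|^2}{4\kappa}\Big)\qquad(u\in\mathbb R^\Lambda).\tag{5}$$

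The size and construction time are $\mathrm{poly}(|\Lambda|)\,(2\kappa)^{O_\varepsilon(1)}$.

It is essential that $Q$ does not depend on $\Lambda$.

*Proof.* **Construction.** Let $h$ be the least integer with $4^{-h}\le\varepsilon/\kappa$, and put

$$\tau=\varepsilon/3,\quad B=\lceil80/\varepsilon\rceil,\quad J=\lceil B\ln(3\kappa)\rceil,\quad p_j=4^{-h-j},\quad Q=3p_J^{-3/2}.$$

Let $q$ be the least power of two with $q\ge\max\{|\Lambda|,1/p_J\}$. Identify $\Lambda$ with a subset of $\mathbb F_q$.

For each *level* $j=1,\dots,J$, fix a set $Z_j\subseteq\mathbb F_q$ of size $p_jq$. Let $\Omega_j$ consist of $4^j(B-1)^jB^{J-j}$ copies of each polynomial over $\mathbb F_q$ of degree at most 3. For $\omega\in\Omega_j$, let $X_i(\omega)$ be 1 if $\omega(i)\in Z_j$, and 0 otherwise. For uniform $\omega\in\Omega_j$, these bits are 4-wise independent with mean $p_j$.

Let $\Omega$ be the disjoint union of the levels, and define

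$$C_i=\{\omega\in\Omega:X_i(\omega)=1\},\qquad (Tu)_\omega=\sum_{i\in\Lambda}u_i\,(X_i(\omega)-p_j)\quad(\omega\in\Omega_j).$$

The size bound follows from $|\Omega|\le Jq^4(4B)^J$.

Every $C_i$ has exactly

$$D_j=p_j|\Omega_j|=4^{-h}q^4B^J(1-1/B)^j$$

points in level $j$. Put $K=\sum_{j=1}^JD_j$, and define $D_{J+1}$ by the same closed formula. Since $D_j=B(D_j-D_{j+1})$ and $D_1\ge3\kappa D_{J+1}$, for $1\le l\le J+1$ we have

$$\sum_{j=l}^JD_j=B(D_l-D_{J+1}),\qquad\text{and hence}\qquad K\ge2\kappa BD_{J+1}.\tag{6}$$

On level $j$, the vector $\mathbf 1_{C_i}-Te_i$ is constant and equal to $p_j$. Its squared norm is therefore $\sum_jD_jp_j\le\varepsilon K/\kappa$. This proves (4).

**Moments.** Fix $u$. For uniform $\omega\in\Omega_j$, 4-wise independence gives

$$\mathbb E(Tu)_\omega^2=p_j(1-p_j)\|u\|^2,\qquad \mathbb E(Tu)_\omega^4\le3p_j^2\|u\|^4+p_j\|u\|_4^4.\tag{7}$$

Since $p_j\le1/4$, it follows that $\|Tu\|^2\ge\frac34K\|u\|^2$. To prove (5), it thus suffices to show

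$$\sum_\omega\varphi((Tu)_\omega)\le\frac K{2\kappa}\|u\|^2+KQ\|u\|_\infty.\tag{8}$$

We use two pointwise bounds:

$$\varphi(z)\le2|z|,\qquad\varphi(z)\le-z^2+3z^4/\tau^3.\tag{9}$$

The first is immediate. For the second, if $|z|\le\tau$, then $2|z|-\varepsilon\le-\tau\le-z^2$. If $|z|>\tau$, then $2|z|+z^2\le3z^4/\tau^3$.

The amplitude $\sigma_j=\sqrt{p_j}\,\|u\|$ halves from each level to the next. Let $l$ be the first level with $\sigma_l<\tau$, or $l=J+1$ if there is none.

**Levels $j<l$.** Here $\sigma_j\ge2^{l-1-j}\tau$. Also $D_j\le(4/3)^{l-j}D_l$, because $B\ge4$. By (7) and the first bound in (9), these levels contribute at most

$$\sum_{j<l}2|\Omega_j|\sigma_j=\sum_{j<l}\frac{2D_j\|u\|^2}{\sigma_j}\le\frac{4D_l\|u\|^2}{\tau}\sum_{d\ge1}(2/3)^d=\frac8\tau D_l\|u\|^2.$$

**Levels $j\ge l$.** By (7) and the second bound in (9), these levels contribute at most

$$\sum_{j=l}^JD_j\Big(-\frac34\|u\|^2+\frac{9\sigma_j^2}{\tau^3}\|u\|^2+\frac3{\tau^3}\|u\|_4^4\Big).$$

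In this range, $D_j\le D_l$ and $\sum_j\sigma_j^2\le\frac43\tau^2$. If the range is nonempty, then $\|u\|<\tau p_J^{-1/2}$, and so

$$\|u\|_4^4\le\|u\|_\infty\|u\|^3\le\tau^3p_J^{-3/2}\|u\|_\infty .$$

By (6), the contribution is at most

$$\Big(-\frac34B(D_l-D_{J+1})+\frac{12}\tau D_l\Big)\|u\|^2+KQ\|u\|_\infty.$$

This bound also holds when the range is empty, since it is then nonnegative.

**Total.** We have $20/\tau=60/\varepsilon\le\frac34B$, so the total coefficient of $D_l$ is nonpositive. What remains is $\frac34BD_{J+1}\|u\|^2+KQ\|u\|_\infty$. By (6), this proves (8). ∎

## 4. Proof of the lower bound

### Proof of Theorem 1

Take $Q$ from Lemma 6. Choose $t=O_\varepsilon(\log2\kappa)$ with $\kappa Q^22^{-c_1t}\le\varepsilon$. Construct $W,\Lambda,\mathcal H$ by Lemma 5, and then $\Omega,K,C_i,T$ by Lemma 6. Put

$$V=\{(Tu_a)_{a\in W}:u\in\mathcal H\}\subseteq\mathbb R^{W\times\Omega},\qquad k=K|W|.$$

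Let $P$ be the orthogonal projection onto $V$. It is a rational matrix, computable by Gaussian elimination. The objective is

$$f(x)=\|x-\mathbf 1\|^2+(\kappa-1)\|(I-P)x\|^2.$$

To write $f$ with rational data, express $\kappa-1=m_1/m_2=m_1m_2/m_2^2$ as a sum of rational squares $\sum_j r_j^2$. As in [LMW26], the binary expansion of $m_1m_2$ provides such a sum, because each power of two is a square or twice a square. Let $A$ be the stack of $I$ and the matrices $r_j(I-P)$, and let $b=(\mathbf 1,0)$. Then $f(x)=\|Ax-b\|^2$, and

$$A^\top A=I+(\kappa-1)(I-P)$$

has all its eigenvalues in $\{1,\kappa\}$. The size and time bounds follow from the two lemmas.

**Satisfiable case.** Take $u\in\mathcal H$ with $u_a=e_{i(a)}$ for all $a$. Let $x$ have blocks $\mathbf 1_{C_{i(a)}}$. This is a $0/1$ vector with exactly $k$ ones. By (4), $\mathrm{dist}(x,V)^2\le\varepsilon k/\kappa$. Hence

$$G(x)=k-(\kappa-1)\,\mathrm{dist}(x,V)^2\ge(1-\varepsilon)k.$$

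**Unsatisfiable case.** Let $x$ have support $S$ with $|S|\le s$, and set $v=(\kappa-1)Px\in V$. Expanding $f$ gives

$$G(x)=2\langle\mathbf 1+v,x\rangle-\kappa\|x\|^2-\frac{\|v\|^2}{\kappa-1}.$$

For $i\in S$, we have $2(1+v_i)x_i-\kappa x_i^2\le(1+v_i)^2/\kappa$. Also $\kappa/(\kappa-1)\ge1+1/\kappa$. Therefore

$$\kappa G(x)\le\sum_{i\in S}(1+v_i)^2-\Big(1+\frac1\kappa\Big)\|v\|^2.\tag{10}$$

The right side equals

$$\sum_{i\in S}(1+2v_i)-\sum_{i\notin S}v_i^2-\frac{\|v\|^2}\kappa\ \le\ (1+\varepsilon)s+\sum_i\varphi(v_i)-\frac{\|v\|^2}\kappa.$$

Write $v=(Tu_a)_a$ with $u\in\mathcal H$. Sum (5) over the blocks, apply Lemma 5, and maximize over $\|u\|$:

$$\sum_i\varphi(v_i)-\frac{\|v\|^2}\kappa\le K\Big(Q\sqrt{2^{-c_1t}|W|}\,\|u\|-\frac{\|u\|^2}{4\kappa}\Big)\le\kappa Q^22^{-c_1t}K|W|\le\varepsilon k.$$

Thus $\kappa G(x)\le(1+\varepsilon)s+\varepsilon k$, as required.

**Rank version.** The map $\mathcal PX=\mathrm{Diag}(P\,\mathrm{diag}X)$ is an orthogonal projection on square matrices. Use the objective

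$$f(X)=\|X-I\|^2+(\kappa-1)\|X-\mathcal PX\|^2.$$

In the satisfiable case, take $X=\mathrm{Diag}(x)$ with $x$ as above.

In the unsatisfiable case, let $X$ have rank at most $s$, and set $v=(\kappa-1)P\,\mathrm{diag}X\in V$. Then

$$G(X)=2\langle\mathrm{Diag}(\mathbf 1+v),X\rangle-\kappa\|X\|^2-\frac{\|v\|^2}{\kappa-1}.$$

Let $S$ index the $s$ largest values of $|1+v_i|$. By the Eckart–Young theorem, the first two terms sum to at most $\kappa^{-1}\sum_{i\in S}(1+v_i)^2$. So (10) holds, and the rest of the proof is unchanged. ∎

### Proof of Corollary 2

Choose $\varepsilon$ with $\gamma(1-\varepsilon)>(1+\varepsilon)c+\varepsilon$, and apply Theorem 1.

In the satisfiable case, $\gamma\,\mathrm{OPT}_k\ge\gamma(1-\varepsilon)k$. In the unsatisfiable case, every $x$ of sparsity or rank at most $c\kappa k$ has $G(x)\le((1+\varepsilon)c+\varepsilon)k$.

Multiplying $b$ by a constant multiplies all optimal gains by its square, so we may make the gap between these two bounds exceed 1. Evaluating $G$ at a solution of the task then decides $\psi$. This proves part 1.

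For part 2, take $n=2^{\lceil(C\log\nu)^{1/\eta}\rceil}$, which is quasi-polynomial in $\nu$. Apply Theorem 1 with $\kappa(n)$. The logarithm of the resulting dimension is at most $O_\varepsilon(\log\nu)(\log n)^{1-\eta}$. This is at most $\log n$ when $C$ is large enough. Pad to dimension $n$ with new variables, adding their squares to $f$. Padding changes neither the bounds on $A^\top A$ nor any $\mathrm{OPT}_s$. ∎

## 5. The algorithm

Divide $f$ by $\alpha$, so that $\alpha=1$ and $\beta=\kappa$. Let $H_s(w)$ be a nearest point to $w$ in $\Sigma_s$. It keeps the $s$ entries of largest magnitude, or the $s$ largest singular components.

### 5.1 Three inequalities

For real $r>0$, define

$$N_r(u)=\min\Big\{\sum_i\frac{u_i^2}{z_i}:z\in[0,1]^n,\ \sum_iz_i\le r\Big\},\qquad E_r(u)=N_r(u)-\|u\|^2\ge0.$$

Here $z_i=0$ is allowed only when $u_i=0$, and such terms are omitted. The function $N_r$ is convex, because $u^2/z$ is jointly convex.

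For matrices, apply $N_r$ to the singular values. This is again convex, since $N_r$ is convex and invariant under permutations and sign changes [Lew95].

**Lemma 7.** The following hold for vectors and for matrices.

1. $2\langle u,w\rangle\le N_s(u)+\|H_s(w)\|^2$. Equivalently, $\|H_s(w)-w\|^2\le\|u-w\|^2+E_s(u)$.
2. If $0<r\le s$ and $\rho=s/r$, then $\rho E_s(u)+(\rho-1)\,\mathrm{dist}(u,\Sigma_s)^2\le E_r(u)$.
3. If $x\in\Sigma_k$ and $\lambda=\min\{1,r/k\}$, then $N_r(\lambda x)\le\lambda\|x\|^2$.

*Proof.* For part 1, take $z$ optimal for $N_s(u)$. Sum the inequalities $2u_iw_i\le u_i^2/z_i+z_iw_i^2$, and use $\sum_i z_iw_i^2\le\|H_s(w)\|^2$.

For part 2, take $z$ optimal for $N_r(u)$. Set $q_i=\min\{1,\rho z_i\}$ and $U=\{i:q_i=1\}$. Then $\sum_i q_i\le s$ and $|U|\le s$. The left side is therefore at most

$$\sum_{i\notin U}u_i^2\Big[\rho\Big(\frac1{\rho z_i}-1\Big)+\rho-1\Big]=\sum_{i\notin U}u_i^2\Big(\frac1{z_i}-1\Big)\le E_r(u).$$

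For part 3, take $z_i=\lambda$ on the support of $x$ and $z_i=0$ elsewhere.

For matrices, apply these statements to the singular values. Use von Neumann's trace inequality in part 1, and the Eckart–Young theorem in part 2. ∎

### 5.2 The method

Set

$$\rho=\frac{\kappa}{(1-\delta)^2},\qquad r=\frac s\rho,\qquad\theta=\frac{\delta^2}{8\kappa},\qquad m=\Big\lceil\frac1\theta\ln\frac\kappa\varepsilon\Big\rceil.$$

Define the $\delta$-strongly convex function

$$R(u)=\frac\delta2\|u\|^2+\frac{1-\delta}2N_r(u)=\frac12\|u\|^2+\frac{1-\delta}2E_r(u).$$

Start with $v_0=-\nabla f(0)$ and $x_{-1}=H_s(v_0)/\kappa$. For $t=0,\dots,m-1$, compute

$$\begin{aligned}
p_t&=\arg\min_u\ \{R(u)-\langle v_t,u\rangle\},\\
y_t&=H_s(p_t),\\
x_t&=H_s\big(y_t-\nabla f(y_t)/\kappa\big),\\
v_{t+1}&=(1-\theta)v_t+\theta\big(y_t-\nabla f(y_t)\big).
\end{aligned}$$

Return the best of $x_{-1},\dots,x_{m-1}$.

The gradient is queried at the shrunken points $y_t$. The candidates $x_t$ are never fed back into the iteration. The method thus lies outside the class covered by the $2\kappa-1$ lower bound of [LB20].

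**Computing $p_t$.** Write $v=v_t$ and minimize jointly over $u$ and the weights $z$ in $N_r$. For fixed $z$, the minimizer is

$$u_i=\frac{z_iv_i}{1-\delta+\delta z_i}.$$

It remains to maximize the separable concave function $\sum_iv_i^2z_i/(1-\delta+\delta z_i)$. If $v$ has at most $r$ nonzeros, take $z$ to be the indicator of its support. Otherwise, the optimality conditions give

$$z_i=\min\Big\{1,\max\Big\{0,\frac{\mu|v_i|-1+\delta}{\delta}\Big\}\Big\},$$

with $\mu>0$ chosen so that $\sum_i z_i=r$. This sum is monotone and piecewise linear in $\mu$, so sorting its breakpoints finds $\mu$ in $O(n\log n)$ operations. For matrices, von Neumann's inequality shows that the same rule applies to the singular values of $v$.

### 5.3 Proof of Theorem 3

For $y\in\Sigma_s$, define the model

$$\ell_y(u)=f(y)+\langle\nabla f(y),u-y\rangle+\tfrac12\|u-y\|^2+\tfrac{1-\delta}2E_r(u).$$

We can write $\ell_y=a_y+R$, where $a_y$ is affine with gradient $\nabla f(y)-y$. Define

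$$\Phi_0=\ell_0,\qquad\Phi_{t+1}=(1-\theta)\Phi_t+\theta\ell_{y_t}.$$

Up to an additive constant, $\Phi_t(u)=R(u)-\langle v_t,u\rangle$. So $\Phi_t$ is $\delta$-strongly convex with minimizer $p_t$. We use this to define $p_m$ as well.

Put $d_t=f(0)-\min\Phi_t$, and let $\Gamma$ be the gain $G$ of the returned point. We bound $d_t$ below in terms of $\mathrm{OPT}_k$ and above in terms of $\Gamma$.

**Step 1: the lower bound on $d_t$.** By (1), $a_y(x)+\frac12\|x\|^2\le f(x)$ for every $x\in\Sigma_k$, including $x=0$. Let $\lambda=\min\{1,r/k\}$. Lemma 7(3) gives $R(\lambda x)\le\frac\lambda2\|x\|^2$ for $x\in\Sigma_k$. Hence

$$\ell_y(\lambda x)\le(1-\lambda)a_y(0)+\lambda\big(a_y(x)+\tfrac12\|x\|^2\big)\le f(0)-\lambda G(x).$$

Each $\Phi_t$ is a convex combination of such models. Therefore

$$d_t\ge\lambda\,\mathrm{OPT}_k,\qquad\Phi_t(0)\le f(0).\tag{11}$$

**Step 2: initialization.** Since $(1-\delta)\rho\ge1$, Lemma 7(2) gives $R\ge\frac12N_s$. Lemma 7(1) then gives

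$$d_0=\max_u\{\langle v_0,u\rangle-R(u)\}\le\tfrac12\|H_s(v_0)\|^2.$$

By smoothness, $G(x_{-1})\ge\|H_s(v_0)\|^2/(2\kappa)$. Thus

$$\Gamma\ge0,\qquad d_0\le\kappa\Gamma.\tag{12}$$

**Step 3: comparing a candidate with its model.** We claim that for every $u$,

$$f(x_t)\le\ell_{y_t}(u)+\frac{2\kappa}\delta\|u-p_t\|^2.\tag{13}$$

Drop the index $t$. Apply smoothness, and then Lemma 7(1) with $w=y-\nabla f(y)/\kappa$:

$$\begin{aligned}
f(x)&\le f(y)+\langle\nabla f(y),x-y\rangle+\tfrac\kappa2\|x-y\|^2\\
&\le f(y)+\langle\nabla f(y),u-y\rangle+\tfrac\kappa2\|u-y\|^2+\tfrac\kappa2E_s(u).
\end{aligned}$$

It follows that

$$2\big(f(x)-\ell_y(u)\big)\le(\kappa-1)\|u-y\|^2+\kappa E_s(u)-(1-\delta)E_r(u).\tag{14}$$

Let $D=\mathrm{dist}(u,\Sigma_s)$. Since $y$ is a nearest point to $p$ in $\Sigma_s$, we have $\|p-y\|\le\|p-u\|+D$. Hence

$$\|u-y\|^2\le(D+2\|u-p\|)^2\le\frac{D^2}{1-\delta}+\frac4\delta\|u-p\|^2.$$

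Our choice of $\rho$ gives $(1-\delta)\rho\ge\kappa$ and $(1-\delta)^2(\rho-1)\ge\kappa-1$. So Lemma 7(2) implies

$$(1-\delta)E_r(u)\ge\kappa E_s(u)+\frac{\kappa-1}{1-\delta}D^2.$$

Substituting the last two displays into (14) proves (13).

**Step 4: convergence.** Let $\Delta=\|p_{t+1}-p_t\|$. Evaluate $\Phi_{t+1}$ at $p_{t+1}$, and use the strong convexity of $\Phi_t$ together with (13):

$$\min\Phi_{t+1}\ge(1-\theta)\Big(\min\Phi_t+\frac\delta2\Delta^2\Big)+\theta\Big(f(x_t)-\frac{2\kappa}\delta\Delta^2\Big).$$

The coefficient of $\Delta^2$ is $(1-\theta)\delta/2-\delta/4\ge0$. Therefore $d_{t+1}\le(1-\theta)d_t+\theta\Gamma$. With (11) and (12), this gives

$$\lambda\,\mathrm{OPT}_k\le d_m\le(1+\kappa e^{-\theta m})\Gamma\le(1+\varepsilon)\Gamma.$$

Since $r/k=(1-\delta)^2s/(\kappa k)$, we obtain (2). ∎

### 5.4 Proof of Theorem 4

Keep the normalization, $R$, the initialization, and the rules for $p_t$ and $v_{t+1}$. Use instead

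$$\theta=\frac{\varepsilon\delta^2}{16n^2\kappa^3},\qquad m=\Big\lceil\frac1\theta\ln\frac{2\kappa}\varepsilon\Big\rceil.$$

Choose $y_t$ and $x_t$ as follows. Write $p=p_t$, and let $z$ attain $N_r(p)$; the weights computed in Section 5.2 do so. Set $q_i=\min\{1,\rho z_i\}$ and $U=\{i:q_i=1\}$. Let $y_t$ be $p$ restricted to $U$, and put $w=y_t-\nabla f(y_t)/\kappa$. Let $x_t$ be $w$ restricted to $U$ together with the $s-|U|$ largest remaining coordinates in magnitude.

Now $x_t-y_t$ is $s$-sparse, so the weaker smoothness assumption applies to it. Steps 1 and 2 remain valid as written.

Since $q_i=1$ on $U$ and $\sum_i q_i\le s$, we have $\|x_t\|^2\ge\sum_i q_iw_i^2$. As in Lemma 7(1), this gives

$$\|x_t-w\|^2\le\|p-w\|^2+\sum_ip_i^2(1/q_i-1).$$

The derivation of (14), with $u=p$, now yields

$$2\big(f(x_t)-\ell_{y_t}(p)\big)\le\sum_{i\notin U}p_i^2\Big[\kappa-1+\kappa\Big(\frac1{\rho z_i}-1\Big)-(1-\delta)\Big(\frac1{z_i}-1\Big)\Big]\le0.$$

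The last inequality holds because the bracket equals $-\delta-\delta(1-\delta)/z_i$.

The function $\ell_{y_t}-\Phi_t$ is affine with gradient $-g_t$, where $g_t=y_t-\nabla f(y_t)-v_t$. Hence, for every $u$,

$$\Phi_{t+1}(u)\ge(1-\theta)\min\Phi_t+\theta f(x_t)+\tfrac\delta2\|u-p_t\|^2-\theta\langle g_t,u-p_t\rangle.$$

Minimizing over $u$ gives

$$d_{t+1}\le(1-\theta)d_t+\theta\Gamma+\frac{\theta^2\|g_t\|^2}{2\delta}.\tag{15}$$

We show by induction that $d_t\le2\kappa\Gamma$. The base case is (12). Suppose the bound holds through time $t$. By strong convexity and (11), for all $j\le t$,

$$\|y_j\|^2\le\|p_j\|^2\le2d_j/\delta\le4\kappa\Gamma/\delta.$$

The Hessian $Z$ of $f$ is positive semidefinite with diagonal entries at most $\kappa$, so $\|I-Z\|_{\rm op}\le n\kappa$. Since $\nabla f$ is affine, $g_t=(I-Z)(y_t-\bar y)$ for a convex combination $\bar y$ of $0,y_0,\dots,y_{t-1}$. Thus $\|g_t\|^2\le16n^2\kappa^3\Gamma/\delta$, and (15) becomes

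$$d_{t+1}\le(1-\theta)d_t+\theta(1+\varepsilon/2)\Gamma.$$

This closes the induction. Iterating it gives $d_m\le(1+\varepsilon/2+\kappa e^{-\theta m})\Gamma\le(1+\varepsilon)\Gamma$. Together with (11), this proves (2). ∎

## 6. What remains open

The lower bound covers condition numbers up to $2^{(\log n)^{1-\eta}}$, but not $\kappa=n^{\Omega(1)}$. Our hard design matrices may be dense, whereas those of [LMW26] have at most two nonzeros per row. We do not prove NP-hardness for that special class.
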